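\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{Question}[teo]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\mult}{mult}

\title[Components of moduli spaces of stable log surfaces]{The connected components of the moduli spaces of stable log surfaces}
\author{Claude}
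\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To any projective scheme $X$ over $\Q$ we attach a family of stable pairs of dimension two, with suitable real weights. We show that this family identifies $X$ with a union of connected components of the moduli stack of stable pairs. With rational weights the same holds up to nilpotents.

Hence a complex scheme is a connected component of a moduli space of stable log surfaces if and only if it is connected, projective and defined over a number field. In particular, every action of $\Gal(\Qb/\Q)$ on the components or on the cohomology of a projective scheme occurs in these moduli spaces.

We also show that every morphism of projective schemes over $\Q$ is obtained by forgetting part of the boundary.
\end{abstract}
\maketitle

\section*{Introduction}

Since Gieseker's work \cite{gi} of 1977 one knows that each connected component of the moduli space of surfaces of general type is a quasi-projective scheme defined over a number field. Bauer, Catanese and Grunewald \cite{bcg} proved that $\Gal(\Qb/\Q)$ permutes these components faithfully. Gonz\'alez-Diez and Jaikin-Zapirain \cite{gj} then showed that the isolated points given by Beauville surfaces suffice for this.

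These theorems concern the set of components. One would like to know which schemes the components are. We answer this question for the compact moduli spaces of surfaces with a boundary.

Fix a vector of \emph{weights} $\ba=(a_0,\dots,a_r)$, with $a_i\in(0,1]$. A \emph{stable log surface} with these weights is a projective surface $Z$ with effective integral divisors $D_0,\dots,D_r$, such that $(Z,\sum a_iD_i)$ is semi-log-canonical and $K_Z+\sum a_iD_i$ is ample. The $D_i$ may be nonreduced and may have common components, and isomorphisms have to respect each $D_i$. We denote by $\M(\ba)$ the moduli stack over $\Q$ of these objects, that is, the Koll\'ar--Shepherd-Barron--Alexeev stack in the form given in \cite{ko}. Its connected components have projective coarse moduli spaces.

Our main result says that no further restriction exists.

\begin{teo}\label{main}
Let $X$ be a projective scheme over $\Q$. Then there are weights $\ba$ such that $X$ is isomorphic over $\Q$ to an open and closed substack of $\M(\ba)$. The pairs parametrized by $X$ are purely log terminal, and their surfaces are rational, with only singularities of type $A$.
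\end{teo}

Here $X$ may be reducible, nonreduced and of any dimension.

\begin{teo}\label{char}
A scheme over $\C$ is isomorphic to a connected component of the coarse moduli space of some $\M(\ba)_\C$ if and only if it is connected, projective and can be defined over $\Qb$.
\end{teo}

Dimension two is the first in which this can happen. For pairs of dimension one the components are quotients of Hassett's spaces \cite{ha}, hence normal varieties defined over $\Q$.

The weights in Theorem \ref{main} are linearly independent over $\Q$. This is needed only to control the nilpotent structure.

\begin{teo}\label{rational}
For every projective scheme $X$ over $\Q$ there are rational weights $\ba$ and a closed immersion $X\to\M(\ba)$ with open image.
\end{teo}

\begin{cor}\label{galois}
In each of the following statements $\ba$ is a suitable vector of rational weights.
\begin{enumerate}
\item Every finite set with a continuous action of $\Gal(\Qb/\Q)$ embeds equivariantly in the set of connected components of $\M(\ba)_{\Qb}$. In particular the action on the components of all these spaces is faithful.
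\item For every projective scheme $X$ over $\Q$, the Galois module $H^i(X_{\Qb},\Z_\ell)$ is a direct summand of $H^i(\M(\ba)_{\Qb},\Z_\ell)$ for all $i$ and $\ell$.
\item If $\sigma\in\Gal(\Qb/\Q)$ is neither the identity nor complex conjugation, there is a connected component $\mathfrak N$ of $\M(\ba)_{\Qb}$ such that $\mathfrak N(\C)$ and $\mathfrak N^\sigma(\C)$ have nonisomorphic fundamental groups.
\end{enumerate}
\end{cor}

Thus Serre's phenomenon \cite{se} of nonhomeomorphic conjugates occurs for the components themselves.

Moduli spaces with different weights are related by lowering weights and passing to log canonical models, see \cite{ha} and \cite{abip}. These maps are also arbitrary.

\begin{teo}\label{forget}
Let $\varphi\colon X\to Y$ be a morphism of projective schemes over $\Q$. Then there are weights $\ba=(\ba',\ba'')$ and open and closed immersions $X\subset\M(\ba)$, $Y\subset\M(\ba')$, such that $\varphi$ is the map which deletes the divisors belonging to $\ba''$ and passes to the log canonical model.
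\end{teo}

Our method is to fix a rigid rational surface containing a curve $\Ga\cong\PP^1$ of weight one, and to blow up effective divisors of $\Ga$ one after the other. The centres move in complete linear systems, and no collision of points destroys stability. A curve of small weight through the first $k$ centres imposes one linear condition on the product of their equations. These linear conditions are enough to define any projective scheme.

The first section contains this last reduction. The second treats the blow-ups and the third the rigid surface. The theorems are proved in the fourth section.

The method needs a boundary, with small weights depending on $X$. We do not settle the corresponding question for Gieseker's space, where the boundary is empty.

The closest earlier results, besides \cite{bcg} and \cite{gj}, descend from Mn\"ev's theorem \cite{mn}. Vakil \cite{va} showed that every singularity defined over $\Z$ occurs on the moduli space of surfaces of general type, locally and up to smooth factors. Easton and Vakil \cite{ev} obtained in this way a faithful Galois action on the irreducible components. Keel and Tevelev \cite{kt} found arbitrary singularities on the boundary strata of compact moduli spaces of line arrangements. Mn\"ev's construction requires its points to stay distinct, whereas here we must control a whole compact component.

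We borrow several ideas. Colliding divisors of small weight come from \cite{ha}, and blow-ups on a boundary curve of weight one are familiar from Looijenga pairs \cite{ghk}. The passage to bilinear equations is close to Reineke's argument for quiver Grassmannians \cite{re}. Our rigid surface comes from a small von Staudt construction.

The last section contains explicit examples.

\section{Towers of binary forms}\label{towers}

Let $\Pi_d$ be the space of polynomials of degree at most $d$ in $\Q[t]$, identified with $H^0(\PP^1,\hol(d))$. The space $\PP(\Pi_d)$ of lines in $\Pi_d$ parametrizes the effective divisors of degree $d$ on $\PP^1$.

\begin{df}
A \emph{tower} of height $s$ consists of positive integers $d_1,\dots,d_s$ and, for each $k$, a finite nonempty set $\Lambda_k$ of linear forms on $\Pi_{n_k}$, where $n_k=d_1+\dots+d_k$. The zero form is allowed. We let
$$X_k\subset\PP(\Pi_{d_1})\times\dots\times\PP(\Pi_{d_k})$$
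be the closed subscheme defined by the equations
$$\la(f_1f_2\cdots f_j)=0\qquad(j\le k,\ \la\in\Lambda_j),$$
and we put $X_0=\Spec\Q$.
\end{df}

Dropping the last factor gives morphisms $X_k\to X_{k-1}$.

\begin{prop}\label{encode}
Every morphism $\varphi\colon X\to Y$ of projective schemes over $\Q$ is isomorphic to $X_4\to X_2$ for some tower of height four.
\end{prop}

\begin{proof}
Embed $Y$ and $X$ in projective spaces. For large $m$, the scheme $Y$ is cut out by forms of degree $m$, and the graph $\{(\varphi(x),x)\}$ by forms of bidegree $(m,m)$. Apply the $m$-th Veronese embedding to both spaces, and recall that its image is cut out by quadrics. After enlarging the ambient spaces and multiplying equations by monomials, we may assume that $Y\subset\PP^{e-1}$ is cut out by quadrics and the graph in $\PP^{e-1}\times\PP^{e-1}$ by forms of bidegree $(2,2)$, where $e\ge2$.

Let $u_1,\dots,u_4$ be the coordinate vectors on $(\PP^{e-1})^4$. The subscheme $\{u_1=u_2\in Y\}$ is defined by bilinear equations: the $2\times2$ minors of $(u_1,u_2)$ and the polarizations of the quadrics. Given these, the conditions that $u_3=u_4$ and that $(u_1,u_3)$ lie on the graph are defined by quadrilinear equations: the minors of $(u_3,u_4)$ multiplied by all products $u_{1i}u_{2j}$, and the polarizations of the forms of bidegree $(2,2)$. So there are subspaces $W_k\subset(\Q^e)^{\otimes k}$, with $W_1$ and $W_3$ the whole spaces, such that the conditions $u_1\otimes\dots\otimes u_k\in W_k$ define $Y$ when imposed for $k\le2$ and $X$ when imposed for $k\le4$. The projection between these two schemes is $\varphi$.

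We now use Kronecker's substitution. Put $d_k=(e-1)e^{4-k}$ and identify the $k$-th copy of $\Q^e$ with
$$U_k=\langle\,t^{ie^{4-k}}\mid0\le i<e\,\rangle\subset\Pi_{d_k}.$$
The multiplication map
$$U_1\otimes\dots\otimes U_{k-1}\otimes\Pi_{d_k}\to\Pi_{n_k}$$
is injective, since the exponents coming from the first $k-1$ factors are distinct multiples of $e^{5-k}>d_k$. Let $\Lambda_k$ be a finite nonempty set of linear forms cutting out the image of $W_k$.

Take a local $\Q$-algebra $R$ and unimodular vectors $f_i\in U_i\otimes R$ for $i<k$, and $f_k\in\Pi_{d_k}\otimes R$. By injectivity, $f_1\cdots f_k$ satisfies the equations $\Lambda_k$ if and only if $f_1\otimes\dots\otimes f_k\in W_k\otimes R$. This forces $f_k\in U_k\otimes R$, because $f_1\otimes\dots\otimes f_{k-1}$ is unimodular. By induction, $X_k$ is the scheme defined by $W_1,\dots,W_k$.
\end{proof}

\section{Blowing up a divisor of a curve}\label{blow}

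From now on an \emph{Artin ring} is a local Artinian $\Qb$-algebra with residue field $\Qb$. A \emph{relative divisor} is an effective Cartier divisor which is flat over the base.

Let $W\to T$ be a flat family of normal surfaces in characteristic zero. Let $\xi$ be a subscheme of its smooth locus, finite and flat over $T$, and locally defined by two equations $y,f$. The blow-up $\pi\colon W'\to W$ of $\xi$ is locally the hypersurface $y\alpha=f\beta$ in $W\times\PP^1$. Hence it is flat over $T$ and commutes with base change. The exceptional divisor $E=\pi^{-1}(\xi)$ is a relative divisor, $-E$ is $\pi$-ample, and
\begin{equation}\label{push}
R\pi_*\hol_{W'}=\hol_W,\qquad R\pi_*\hol_{W'}(-E)=\mathcal I_\xi.
\end{equation}
Thus, for a line bundle $L$ on $W$, the sections of $\pi^*L$ are those of $L$, and the sections of $\pi^*L(-E)$ are the sections of $L$ vanishing on $\xi$.

\begin{lem}\label{crepant}
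Assume that $\xi$ is a relative divisor on a relative divisor $\Ga\subset W$ which is smooth over $T$.
\begin{enumerate}
\item $\Ga':=\pi^*\Ga-E$ is a relative divisor in the smooth locus of $W'\to T$. It maps isomorphically onto $\Ga$, and $E|_{\Ga'}=\xi$.
\item The fibres of $W'\to T$ are normal, and their singular points on $E$ are of type $A$.
\item On each fibre, $K_{W'}=\pi^*K_W+E$, and so $K_{W'}+\Ga'=\pi^*(K_W+\Ga)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose local coordinates $(t,y)$ with $\Ga=\{y=0\}$ and $f=f(t)$. The chart $\alpha=1$ is smooth, with coordinates $(t,\beta)$ and $y=f\beta$. There $E=\{f=0\}$, $\Ga'=\{\beta=0\}$ and $dt\wedge dy=f\,dt\wedge d\beta$. This chart contains the generic points of $E$. The chart $\beta=1$ is $y\alpha=f(t)$ and does not meet $\Ga'$. A root of $f$ of multiplicity $m\ge2$ gives there a point of type $A_{m-1}$.
\end{proof}

Deformations of such a blow-up are again blow-ups.

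\begin{lem}\label{down}
Let $T=\Spec\Qb$, and let $W'_R$ be a flat deformation of $W'$ over an Artin ring $R$.
\begin{enumerate}
\item Suppose that $E$ lifts to a relative divisor $E_R$. Then $W'_R$ is the blow-up of a flat deformation $W_R$ of $W$ along a flat deformation $\xi_R$ of $\xi$, with exceptional divisor $E_R$.
\item In the situation of Lemma \ref{crepant}, suppose that $\Ga'$ lifts to a relative divisor $\Ga'_R$. Then $E$ has a lift for which $\xi_R$ is a relative divisor on a relative divisor $\Ga_R\subset W_R$, and $\Ga'_R=\pi^*\Ga_R-E_R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal F$ be an $R$-flat coherent sheaf on $W'_R$ whose reduction $\mathcal F_0$ satisfies $R^1\pi_*\mathcal F_0=0$. By induction on the length of $R$, the sheaf $\pi_*\mathcal F$ is flat with reduction $\pi_*\mathcal F_0$. For $\mathcal F=\hol$ this gives a flat deformation $W_R$ of $W$ and a morphism $\pi\colon W'_R\to W_R$ (cf.\ \cite{wa}).

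1) Take $\mathcal F=\hol(-E_R)$. By \eqref{push}, the ideal $\mathcal I=\pi_*\mathcal F$ defines a flat deformation $\xi_R$ of $\xi$. It generates $\hol(-E_R)$, since this holds on the closed fibre. We get a morphism from $W'_R$ to the blow-up of $\xi_R$. Both schemes are flat and the morphism is an isomorphism on closed fibres, so it is an isomorphism.

2) The map $\Ga'_R\to W_R$ is a closed immersion, since it is one on the closed fibre. Its image $\Ga_R$ is a flat deformation of $\Ga$, hence a relative divisor. The equation of $\pi^*\Ga_R$ vanishes on $\Ga'_R$, so $E_R:=\pi^*\Ga_R-\Ga'_R$ is a relative divisor lifting $E$. Now apply 1). The ideal $\mathcal I$ contains the equation of $\Ga_R$, so $\xi_R\subset\Ga_R$. Being finite and flat, $\xi_R$ is a relative divisor on this smooth curve.
\end{proof}

\section{A rigid rational surface with prescribed linear systems}\label{rigid}

Fix an integer $N\ge4$. Let $P=\PP^1\times\PP^1$, with affine coordinates $(t,y)$, and let $S$ be the blow-up of $P$ at the points $(i,j)$, $0\le i,j\le N$, and at $(\infty,\infty)$. We write $v,h$ for the pullbacks of the classes of a vertical and of a horizontal line. The exceptional curves are $e_{ij}$ and $e_\infty$, and we put $e=\sum e_{ij}$.

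The \emph{fixed curves} on $S$ are the strict transforms of the following curves:
\begin{itemize}
\item the curve $y=\infty$, whose strict transform we call $\Ga$ and identify with the $t$-line;
\item the \emph{lines} $V_i=\{t=i\}$ for $i\in\{0,\dots,N,\infty\}$ and $H_j=\{y=j\}$ for $0\le j\le N$;
\item the three \emph{graphs} $y=t$, $y=t+1$ and $y=2t$.
\end{itemize}

All our surfaces have $H^1(\hol)=0$. So a line bundle on a deformation over an Artin ring is determined by its restriction to the closed fibre.

\begin{prop}\label{Srigid}
A flat deformation of $S$ over an Artin ring $R$, together with relative divisors lifting the fixed curves, is trivial.
\end{prop}

\begin{proof}
The $(-1)$-curves lift, and $P$ is rigid. By Lemma \ref{down}, the deformation is therefore a blow-up of $P_R$ along sections $p_{ij}$ and $p_\infty$. By \eqref{push}, each lifted fixed curve comes from a divisor on $P_R$ of the original bidegree, containing the sections which lift the centres on the original curve.

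The lines and $\Ga$ thus give points $t_i,y_j\in\PP^1(R)$ with $p_{ij}=(t_i,y_j)$ and $p_\infty=(t_\infty,y_\infty)$. By an automorphism of $P_R$ lifting the identity, we may assume that
$$t_0=y_0=0,\qquad t_1=y_1=1,\qquad t_\infty=y_\infty=\infty.$$
The three graphs lift to graphs of elements of $\PGL_2(R)$ fixing $\infty$. The first also fixes $0$ and $1$. So it is the identity, and $y_i=t_i$ for all $i$. The second is $t\mapsto qt+1$, where $q$ reduces to $1$, and it gives $t_{i+1}=qt_i+1$. The third is $t\mapsto t_2t$, and it gives $t_4=t_2^2$. Hence
$$(1+q)(1+q^2)=(1+q)^2.$$
Since $q$ and $1+q$ are units, $q=1$. Therefore $t_i=y_i=i$, and all the fixed curves are constant.
\end{proof}

\begin{lem}\label{ample}
Let $B$ be the sum of all the lines. Then $A=K_S+\Ga+\frac23B$ is ample.
\end{lem}

\begin{proof}
We have $K_S=-2v-2h+e+e_\infty$, $\Ga=h-e_\infty$, $V_\infty=v-e_\infty$ and
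$$\sum_{i=0}^NV_i=(N+1)v-e,\qquad\sum_{j=0}^NH_j=(N+1)h-e.$$
Therefore
\begin{align*}
3A&=(2N-2)v+(2N-1)h-e-2e_\infty\\
&=\sum_{i=0}^NV_i+2\Ga+(N-3)v+(2N-3)h.
\end{align*}
By the first expression, $3A$ has degree $1$ on $e_{ij}$, degree $2$ on $e_\infty$, degree $N-2$ on $V_0,\dots,V_N$ and degree $2N-4$ on $\Ga$. By the second, it is effective and has positive degree on every other irreducible curve. Nakai's criterion applies.
\end{proof}

For later use we note that the same formulae give
\begin{equation}\label{classes}
K_S+\Ga+\sum_{i=0}^NV_i=(N-1)v-h,\quad K_S+\Ga+\sum_{j=0}^NH_j=-2v+Nh.
\end{equation}
These two classes are linearly independent.

\begin{prop}\label{system}
Let $\la$ be a linear form on $\Pi_n$. If $N$ is large enough, there is a line bundle $L_\la$ on $S$, of degree $n$ on $\Ga$, such that restriction to $\Ga$ maps $H^0(S,L_\la)$ isomorphically onto $\ker\la\subset\Pi_n$.
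\end{prop}

\begin{proof}
Put $c_i=(-1)^i\binom{n+1}{i}$. Evaluation at $0,\dots,n+1$ identifies $\Pi_n$ with the hyperplane $\sum c_ig_i=0$ in $\Q^{n+2}$. In particular we can write
$$\la(F)=\sum_{i=0}^{n+1}c_iy_iF(i),\qquad y_i\in\Q.$$
The kernel of $\la$ does not change if we multiply all $y_i$ by a nonzero constant, or add a constant to all of them. So we may assume that they are nonnegative integers. Take $N\ge n+1$ and $N\ge\max y_i$, and put
$$L_\la=nv+h-\sum_{i=0}^{n+1}e_{i,y_i}.$$
Its sections are the forms $F(t)y-G(t)$, with $F,G\in\Pi_n$ and $G(i)=y_iF(i)$ for $0\le i\le n+1$. The restriction of such a form to $\Ga$ is $F$. Given $F$, the polynomial $G$ is unique, and it exists if and only if $\la(F)=0$.
\end{proof}

\section{Connected components of moduli spaces associated to towers}

We use the following facts from \cite[Chapters 7 and 8]{ko}, see in particular Theorem 8.2 there.

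\begin{itemize}
\item[(M1)] $\M(\ba)$ is a disjoint union of proper Deligne--Mumford stacks over $\Q$ with projective coarse moduli spaces.
\item[(M2)] A flat projective family of normal Gorenstein surfaces, with relative divisors $D_i$ such that all geometric fibres are stable, is an object of $\M(\ba)$.
\item[(M3)] In any object $(Z\to T;D_i)$ of $\M(\ba)$ the morphism is flat and $K_{Z/T}+\sum a_iD_i$ is $\R$-Cartier. Each $D_i$ is a relative divisor on an open set whose complement is finite in each fibre. Both $D_i$ and its base changes are determined by the restriction to this open set.
\end{itemize}

Fix a tower of height $s$, and choose $N\ge4$ so that Proposition \ref{system} applies to all of its linear forms. Over $X_k$ we have universal relative divisors $\xi_1,\dots,\xi_k$ on $\Ga\times X_k$, with equations $f_1,\dots,f_k$.

We define families of surfaces $Z_k\to X_k$, containing relative divisors $\Ga_k\cong\Ga\times X_k$. Start with $Z_0=S$ and $\Ga_0=\Ga$. To get $Z_k$, pull back $Z_{k-1}$ to $X_k$ and blow up $\xi_k\subset\Ga_{k-1}$. Let $E_k$ be the exceptional divisor, and let $\Ga_k$ be the pullback of $\Ga_{k-1}$ minus $E_k$. By Lemma \ref{crepant} the fibres are rational surfaces with only singularities of type $A$.

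Let $\la\in\Lambda_k$. On $X_k$ the product $f_1\cdots f_k$ lies in $\ker\la$. By Proposition \ref{system} there is a unique family $C_\la\subset S\times X_k$ of members of $|L_\la|$ with
$$C_\la|_\Ga=\xi_1+\dots+\xi_k.$$
No member of this family contains $\Ga$. By repeated use of Lemma \ref{crepant},
$$D_\la:=C_\la-E_1-\dots-E_k$$
is a relative divisor on $Z_k$. Here and below we omit pullbacks from the notation.

\begin{df}
The \emph{marked divisors} on $Z_k$ are $\Ga_k$, the pullbacks from $S$ of the lines and of the graphs, and the pullbacks of the $D_\la$ with $\la\in\Lambda_j$, $j\le k$. We give $\Ga_k$ weight one. Once the other weights are chosen, $\Delta_k$ denotes the weighted sum of the marked divisors.
\end{df}

By Lemma \ref{crepant} we have, on each fibre,
\begin{equation}\label{step}
K_{Z_k}+\Delta_k=(K_{Z_{k-1}}+\Delta_{k-1})+\sum_{\la\in\Lambda_k}a_\la D_\la.
\end{equation}

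\begin{prop}\label{stable}
There is a nonempty open set $\Omega$ of choices of the remaining weights for which, for every $k$, all geometric fibres of $(Z_k,\Delta_k)\to X_k$ are stable and purely log terminal (plt).
\end{prop}

\begin{proof}
The degree with respect to a very ample divisor bounds the multiplicities of a curve. Hence there is $\delta>0$ with the following property. If $C$ is a combination, with coefficients in $[0,\delta)$, of the three graphs and of one member of each $|L_\la|$, then
$$C\cdot\Ga<\tfrac13\qquad\text{and}\qquad\mult_pC<\tfrac13\ \text{ for all }p\in S.$$
If moreover $C$ does not contain $\Ga$, then $(S,\Ga+\frac23B+C)$ is plt. Near $\Ga$ this follows from inversion of adjunction \cite[Theorem 5.50]{km}, since $B|_\Ga$ is reduced and so $(\frac23B+C)|_\Ga$ has coefficients less than one. Away from $\Ga$, the boundary $\frac23B+\frac13(3C)$ is a convex combination of the log canonical boundary $B$ and the klt boundary $3C$.

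Give the lines weights less than $\frac23$, and the graphs and the $D_\la$ weights less than $\delta$. On each fibre, $K_{Z_k}+\Delta_k$ is then the pullback of some $K_S+\Ga+\frac23B+C$ minus an effective divisor. So the fibre is plt.

By Lemma \ref{ample}, $K_S+\Delta_0$ is ample if the weights of the lines are close to $\frac23$ and those of the graphs are small. Suppose that $K_{Z_{k-1}}+\Delta_{k-1}$ is ample over $X_{k-1}$. Each $D_\la$ with $\la\in\Lambda_k$ is relatively ample for the $k$-th blow-up. By \eqref{step}, $K_{Z_k}+\Delta_k$ is ample over $X_k$ for all small positive $a_\la$. Here we use that $\Lambda_k$ is nonempty. All the conditions imposed on the weights are open.
\end{proof}

Fix weights in $\Omega$, and let $\ba$ be the full vector of weights on $Z_s$. By (M2) we get a morphism
$$u\colon X_s\to\M(\ba).$$

\begin{prop}\label{closed}
The morphism $u$ is a closed immersion.
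\end{prop}

\begin{proof}
By (M1), $u$ is proper, so it suffices to show that it is a monomorphism. This can be checked on Artin rings $R$. Let $x,x'\in X_s(R)$, and let $\theta\colon Z_x\to Z_{x'}$ be an isomorphism of the corresponding marked families. We must show that $x=x'$ and that $\theta$ is the identity.

The canonical class plus $\Ga_s$ is the pullback of $K_S+\Ga$. So $\theta$ preserves the two classes \eqref{classes}. The Picard groups are torsion free, hence $\theta$ preserves $v$ and $h$. By \eqref{push}, these line bundles define the maps to $P_R$. Thus $\theta$ covers an element of $\PGL_2(R)\times\PGL_2(R)$. This element preserves the lines $t=0,1,2$ and $y=0,1,2$, so it is trivial.

Let $U\subset P_R$ be the complement of the finitely many points lying under the centres of the blow-ups. It is a schematically dense open subset of both families, and $\theta$ is the identity on it. Hence, for each $\la$, the forms $Fy-G$ defining $C_\la$ at $x$ and at $x'$ differ by a unit of $H^0(U,\hol)=R$. So the products $f_1\cdots f_k$ at $x$ and at $x'$ are proportional, for every $k$. As the $f_i$ are not zero divisors in $R[t]$, we get $x=x'$. Finally $\theta$ is the identity, since it is so on $U$.
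\end{proof}

\begin{prop}\label{cartierdef}
Let $(Z_R;D_{i,R})$ be an object of $\M(\ba)$ over an Artin ring $R$, whose closed fibre lies in $X_s$. If all $D_{i,R}$ are relative divisors, then the object comes from a point of $X_s(R)$.
\end{prop}

\begin{proof}
Apply part 2) of Lemma \ref{down} $s$ times, starting from the lift of $\Ga_s$. This exhibits $Z_R$ as an iterated blow-up of a deformation $(S_R,\Ga_R)$ of $(S,\Ga)$, along relative divisors $\xi_{1,R},\dots,\xi_{s,R}$ of $\Ga_R$.

Line bundles are determined by their closed fibres. So by \eqref{push} the lifted lines and graphs are pullbacks of relative divisors on $S_R$. By Proposition \ref{Srigid} we may assume that $S_R$ and all the fixed curves are constant. Then $\xi_{k,R}$ is defined by a unimodular vector $f_k\in\Pi_{d_k}\otimes R$.

Let $\la\in\Lambda_k$. The lift of $D_\la$ has class $L_\la-E_{1,R}-\dots-E_{k,R}$. By \eqref{push} it equals $C-E_{1,R}-\dots-E_{k,R}$, where $C$ is defined by an element of $H^0(S,L_\la)\otimes R$. The closed fibre of $C$ does not contain $\Ga$. By Lemma \ref{crepant},
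$$C|_{\Ga_R}-\xi_{1,R}-\dots-\xi_{k,R}$$
is a relative divisor. It has degree zero, so it is empty. Therefore the equation of $C$ restricts on $\Ga_R$ to $f_1\cdots f_k$ times a unit of $R$. By Proposition \ref{system}, $\la(f_1\cdots f_k)=0$, and $C$ is determined by this product. Hence $(f_1,\dots,f_s)$ is a point of $X_s(R)$, and it induces the given object.
\end{proof}

The marked divisors pass through singular points of the surfaces, so the hypothesis of Proposition \ref{cartierdef} has to be verified. This is where the choice of weights enters.

\begin{lem}\label{cartier}
Let $(Z_R;D_{i,R})$ be an object of $\M(\ba)$ over an Artin ring $R$, whose closed fibre lies in $X_s$.
\begin{enumerate}
\item If $D_{i,R}$ is $\Q$-Cartier, then it is a relative divisor.
\item If the entries of $\ba$ are linearly independent over $\Q$, then every $D_{i,R}$ is $\Q$-Cartier.
\end{enumerate}
\end{lem}

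\begin{proof}
Let $p$ be a closed point. Let $U_R$ and $U$ be the punctured spectra at $p$ of $Z_R$ and of its closed fibre $Z$. Both local rings are Cohen--Macaulay of dimension two, so functions on the punctured spectra extend over $p$. By (M3), $D_{i,R}$ has a class in $\Pic(U_R)$.

1) This class is torsion. It restricts to zero in $\Pic(U)$, because the marked divisors of $Z$ are Cartier. Units on $U$ extend over $p$, and therefore lift to $U_R$. So, if $\mathfrak m$ is the maximal ideal of $R$, then
$$\ker\bigl(\Pic(U_R)\to\Pic(U)\bigr)=H^1(U,1+\mathfrak m\hol_{U_R})\cong H^1(U,\mathfrak m\hol_{U_R}),$$
the last isomorphism being the logarithm. This is a $\Q$-vector space, so the class is zero. Hence $D_{i,R}$ is defined near $p$ by one function, whose reduction is nonzero.

2) Since $Z$ is Gorenstein, $K_{Z_R/R}$ is Cartier. By (M3) we get $\sum[D_{i,R}]\otimes a_i=0$ in $\Pic(U_R)\otimes\R$. By linear independence, each $[D_{i,R}]$ vanishes in $\Pic(U_R)\otimes\Q$.
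\end{proof}

\begin{teo}\label{component}
If the weights lie in $\Omega$ and the entries of $\ba$ are linearly independent over $\Q$, then $u\colon X_s\to\M(\ba)$ is an open and closed immersion.
\end{teo}

\begin{proof}
It is a closed immersion by Proposition \ref{closed}. By Lemma \ref{cartier} and Proposition \ref{cartierdef}, every point of $\M(\ba)$ over an Artin ring factors through $X_s$ as soon as its closed point does. So the ideal of $X_s$ vanishes in the completed local ring at each closed point of $X_s$, and hence near $X_s$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{char}]
Apply Proposition \ref{encode} to the identity of $X$. Since $\Omega$ is open, it contains weights as in Theorem \ref{component}. This proves Theorem \ref{main}.

The conditions in Theorem \ref{char} are necessary by (M1). Conversely, a connected projective scheme over $\Qb$ has a model over a number field. Regard this model as a projective scheme $X$ over $\Q$. The given scheme is a connected component of $X_{\Qb}$, and Theorem \ref{main} applies.
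\end{proof}

\begin{oss}
Lowering the weight of $\Ga$ slightly preserves ampleness and makes the pairs klt. Its exact value is not used in the proofs following Proposition \ref{stable}. So Theorem \ref{main} also holds with klt pairs.
\end{oss}

\subsection{What remains true for rational weights?}

\begin{proof}[Proof of Theorem \ref{rational}]
Write $X=X_s$ and put $n=n_s$. Fix a closed ball in $\Omega$. We claim that, for weights in this ball outside finitely many hyperplanes, the following holds.

\medskip\noindent
{\bf Claim.} If $(\mathcal Z\to T;\mathcal D_i)$ is an object of $\M(\ba)$ over a smooth curve over $\Qb$, and its fibre $(Z;D_i)$ at $o\in T$ lies in $X$, then every $\mathcal D_i$ is $\Q$-Cartier near $Z$.
\medskip

Shrink $T$ so that $\mathcal Z$ is Gorenstein and, by inversion of adjunction, $(\mathcal Z,Z)$ is plt. Take a small $\Q$-factorial modification $\mu\colon\mathcal Z'\to\mathcal Z$, see \cite[Corollary 1.37]{ko13}. Its fibre $Z'$ at $o$ is normal by \cite[Proposition 5.51]{km} and crepant over $Z$. So $Z'$ is dominated by the minimal resolution $\nu\colon\tilde Z\to Z$. Since $K_Z^2=K_S^2-n$, the surface $\tilde Z$ is obtained from $S$ by $n$ blow-ups of points.

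Restrict the strict transform of $\mathcal D_i$ to $Z'$, and pull it back to an effective $\Q$-divisor $\tilde D_i$ on $\tilde Z$. The singularities of $Z'$ are of type $A_m$ with $m<n$, so $n!\,\tilde D_i$ is integral. The divisor
$$F_i=\nu^*D_i-\tilde D_i$$
is $\nu$-exceptional. Since $\sum a_i\mathcal D_i$ is $\R$-Cartier and $\mu$ is small, $\sum a_iF_i=0$. Moreover $F_i=0$ for the divisor $\Ga_s$, which avoids the singular points.

Each $D_i$ is at most the pullback of a member of a fixed linear system on $S$. A blow-up of a point at most doubles the maximal multiplicity of a total transform. Hence the coefficients of the $F_i$ are bounded above by a constant depending only on the tower and on $S$. The relation $\sum a_iF_i=0$ bounds them below, uniformly for weights in our ball.

So, as $\Theta$ ranges over all $\nu$-exceptional curves in all such families, the vector $(\mult_\Theta F_i)_i$ takes only finitely many values. Choose $\ba$ orthogonal to none of the nonzero ones. Then all $F_i$ vanish. The strict transforms of the $\mathcal D_i$ are thus numerically trivial on the fibres of $\mu$ over $Z$. By the relative base point free theorem \cite[Theorem 3.24]{km}, the $\mathcal D_i$ are $\Q$-Cartier near $Z$. This proves the claim.

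Choose rational weights for which the claim holds. By Proposition \ref{closed}, $X$ is a closed substack of $\M(\ba)$. If its underlying set were not open, there would be a family as in the claim, with $T$ connected, whose general fibre does not lie in $X$. But by Lemma \ref{cartier} and Proposition \ref{cartierdef}, the preimage of $X$ in $T$ contains every infinitesimal neighbourhood of $o$. So it is all of $T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{galois}]
Nilpotents affect none of the assertions, so we may use Theorem \ref{rational}. For 1), take the finite \'etale $\Q$-scheme corresponding to the given set. Part 2) is immediate. For 3), by \cite{gj} there is a Beauville surface whose fundamental group is not isomorphic to that of its conjugate under $\sigma$. Take for $X$ a model of this surface over a number field, regarded as a scheme over $\Q$.
\end{proof}

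\subsection{Forgetting part of the boundary}

\begin{proof}[Proof of Theorem \ref{forget}]
By Proposition \ref{encode} we may assume that $\varphi$ is the projection $X_4\to X_2$ of a tower. Choose weights as in Theorem \ref{component}. Let $\ba'$ consist of the weights on $Z_2$, and $\ba''$ of the weights belonging to $\Lambda_3$ and $\Lambda_4$. Theorem \ref{component} applies both to the tower and to its first two levels. It gives open and closed immersions $X_4\subset\M(\ba)$ and $X_2\subset\M(\ba')$.

Delete from $Z_4$ the divisors belonging to $\ba''$. By \eqref{step}, the remaining log canonical divisor is on each fibre the pullback of the ample divisor $K_{Z_2}+\Delta_2$ under the birational contraction
$$Z_4\to Z_2\times_{X_2}X_4.$$
The remaining marked divisors push forward to the marked divisors of the target. So the target is the family of log canonical models, and its classifying map is $\varphi$.
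\end{proof}

In Proposition \ref{stable} the weights of the $D_\la$ have to tend to zero as the tower grows. This leaves the following problem open.

\begin{Question}
Does Theorem \ref{char} remain true if all weights are required to be at least $\frac12$, or if the boundary is empty?
\end{Question}

\section{Explicit examples}

The towers of Proposition \ref{encode} are often larger than necessary. We give three small ones.

The tower of height one with $d_1=d$ and $\Lambda_1=\{0\}$ gives the component $\PP^d$. Its general surface is smooth, and a point of type $A_{m-1}$ appears when $m$ of the centres come together.

Next, let $p(x)=x^m+\sum_{i<m}p_ix^i\in\Q[x]$, with $m\ge2$. Take $d_1=2m-2$ and $d_2=1$, and let $\Lambda_1$ say that $f_1$ is even. Write
$$f_1=\sum_{i<m}u_it^{2i},\qquad f_2=w_0+w_1t,\qquad f_1f_2=\sum c_jt^j.$$
Let $\Lambda_2$ consist of the equations
$$c_{2i+2}=c_{2i+1}\quad(0\le i\le m-2),\qquad c_{2m-1}+\sum_{i<m}p_ic_{2i}=0.$$
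At a point with $w_0=0$ they would force $f_1=0$. So we may put $w_0=1$ and $w_1=x$, and the equations become $u_i=u_0x^i$ and $u_0p(x)=0$. Thus
$$X_2=\Spec\Q[x]/(p).$$
For $p=x^m$ we get an isolated point of multiplicity $m$. For $p$ irreducible we get $m$ rigid pairs, which $\Gal(\Qb/\Q)$ permutes as it permutes the roots of $p$. The surface belonging to a root $\alpha$ is obtained from $S$ by blowing up on $\Ga$ first the zeros of $\sum_{i<m}\alpha^it^{2i}$ and then the point $t=-1/\alpha$.

Finally, take $d_1=6$ and $d_2=2$, and let $\Lambda_1$ say that $f_1=u_0+u_1t^3+u_2t^6$. With $f_1f_2=\sum c_jt^j$, let $\Lambda_2$ consist of
$$c_5+2c_7+3c_0,\qquad c_6+2c_2+3c_4,\qquad c_1+2c_3+3c_8.$$
These are three linear equations for the coefficients of $f_2$, with determinant
$$\det\begin{pmatrix}3u_0&2u_2&u_1\\u_2&3u_1&2u_0\\2u_1&u_0&3u_2\end{pmatrix}=-6\,(u_0^3+u_1^3+u_2^3-6u_0u_1u_2).$$
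This cubic is smooth, so the matrix has rank two along it, and $X_2$ is isomorphic to the cubic. We obtain a connected component which is an elliptic curve.

\begin{thebibliography}{99}

\bibitem{abip} K. Ascher, D. Bejleri, G. Inchiostro, Zs. Patakfalvi, \emph{Wall crossing for moduli of stable log pairs}, Ann. of Math. 198 (2023), 825--866.

\bibitem{bcg} I. Bauer, F. Catanese, F. Grunewald, \emph{Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. 199 (2015), 859--888.

\bibitem{ev} R. Easton, R. Vakil, \emph{Absolute Galois acts faithfully on the components of the moduli space of surfaces: a Belyi-type theorem?}, Int. Math. Res. Not. (2007), no. 20.

\bibitem{gi} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. 43 (1977), 233--282.

\bibitem{gj} G. Gonz\'alez-Diez, A. Jaikin-Zapirain, \emph{The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces}, Proc. Lond. Math. Soc. 111 (2015), 775--796.

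\bibitem{ghk} M. Gross, P. Hacking, S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015), 265--291.

\bibitem{ha} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003), 316--352.

\bibitem{kt} S. Keel, J. Tevelev, \emph{Geometry of Chow quotients of Grassmannians}, Duke Math. J. 134 (2006), 259--311.

\bibitem{ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics 200, 2013.

\bibitem{ko} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Tracts in Mathematics 231, 2023.

\bibitem{km} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, 1998.

\bibitem{mn} N. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346 (1988), 527--543.

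\bibitem{re} M. Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory 16 (2013), 1313--1314.

\bibitem{se} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964), 4194--4196.

\bibitem{va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\bibitem{wa} J. Wahl, \emph{Equisingular deformations of normal surface singularities, I}, Ann. of Math. 104 (1976), 325--356.

\end{thebibliography}

\end{document}
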